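\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\id}{\mathrm{id}}
\newcommand{\be}{\mathbf e}
\newcommand{\bn}{\mathbf n}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The one-third law for scalar dissipation]{On the one-third law for scalar dissipation in the smooth Kraichnan model}
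\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish the stretched exponential law predicted by Chertkov, Falkovich and Kolokolov for the dissipation $\eps=\kappa|\nabla\theta|^2$ of a passive scalar in the Batchelor regime. The scalar is randomly forced and is advected by a smooth Kraichnan flow on $\T^d$, $d\ge2$. For all small diffusivities $\kappa$ and all $p\ge1$, the $L^p$ norm of the stationary dissipation is comparable to $p^2\min\{p,\kappa^{-1}\}$. Hence $-\log\Pp(\eps>x)$ is comparable to $x^{1/3}$ for large $x$ up to $\kappa^{-3}$, and to $(\kappa x)^{1/2}$ beyond. The upper bound rests on a scale-invariant estimate for test functions of mean zero. The lower bound rests on the fact that a stochastic flow stays near the identity for a time $T$ with probability at least $e^{-CT}$.
\end{abstract}

\maketitle

\section{Introduction}

We study large values of the dissipation field $\eps=\kappa|\nabla\theta|^2$ of a passive scalar $\theta$. The scalar is fed by a random source, stirred by a smooth incompressible random flow, and damped by a small diffusivity $\kappa$. This is the Batchelor regime of scalar turbulence \cite{Ba}. The flow is that of Kraichnan's model \cite{Kr68,Kr74}: it is Gaussian, homogeneous and white in time. In the steady state the mean of $\eps$ is fixed by the source and does not depend on $\kappa$. The question is how $\eps$ fluctuates around this mean.

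Simulations show that these fluctuations are far from Gaussian and are well fitted by stretched exponential tails, see for example \cite{HS}. In 1997 Chertkov, Falkovich and Kolokolov \cite{CFK} predicted, in dimension two, that as $\kappa\to0$
\begin{equation}\label{law}
\log\Pp(\eps>x)\approx-\mathrm{const}\cdot x^{1/3},\qquad\text{equivalently}\qquad(\E\eps^p)^{1/p}\approx p^3 .
\end{equation}
Gamba and Kolokolov \cite{GK} extended the computation to all dimensions, and Balkovsky and Fouxon \cite{BF} considered other statistics of the strain; see the review \cite{FGV}. In these works the velocity is replaced by a linear field. The computations of \cite{CFK,GK} use functional integrals and a separation of time scales which is argued for $x\lesssim\log(1/\kappa)$. The behavior at larger $x$ was left open in \cite{CFK}, and it was expected in \cite{GK} to be modified.

The rigorous theory of the Batchelor regime has so far concerned mainly quadratic quantities. For smooth Kraichnan flows, exponential mixing was proved by Gess and Yaroslavtsev \cite{GY} and by Coti Zelati, Drivas and Gvalani \cite{CDG}. Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS} proved a cumulative form of Batchelor's spectrum for stochastic Navier--Stokes flows, together with the bound $(\E\|\theta\|_{H^1}^{2p})^{1/p}\le C_p\kappa^{-1}|\log\kappa|$. Further results on the spectrum and on the Batchelor scale are in \cite{CR,LM,St}. Rigorous tail asymptotics were obtained by Bronski and McLaughlin \cite{BM} for a decaying scalar in a random linear shear, where the moments are explicit. To our knowledge, even a bound on $\E\eps^2$ that is uniform in $\kappa$ was not available for a mixing flow on the torus.

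Here we prove \eqref{law} for the Kraichnan model on $\T^d$, with no linearization of the velocity and with upper and lower bounds that agree up to constants. We also determine its range. The order $1/3$ persists far beyond $\log(1/\kappa)$, up to $x\approx\kappa^{-3}$, and then gives way to the order $1/2$.

Two difficulties are absent for linear velocities. First, the scalar seen at a point has spent a time of order $\log(1/\kappa)$ cascading to the diffusive scale, and an upper bound must lose nothing over this time. We use the cancellation in the gradient of the Green function, and show that the nonlinear distortion accumulated at all smaller scales is summable. Second, large values of $\eps$ require the flow to refrain from mixing for a long time. For a linear flow this is a condition on a finite dimensional diffusion. On the torus it is a condition on a Brownian motion in the diffeomorphism group, and we show that its cost is still only exponential in time.

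\subsection*{Organization of the paper}
Section~\ref{s2} describes the model and states the two main results, the averaging estimate of Lemma~\ref{avg} and the tail law of Theorem~\ref{main}. Lemma~\ref{avg} is proved in Section~\ref{s3}. Section~\ref{s4} bounds from below the probability that the flow stays near the identity. Sections~\ref{s5} and~\ref{s6} prove the upper and the lower bound of Theorem~\ref{main}. The Appendix collects estimates that follow from classical arguments.

\section{Preliminaries and Main Results}\label{s2}

\subsection{The Kraichnan model}
Let $d\ge2$, $\T^d=(\R/2\pi\Z)^d$ and $0<\kappa\le1$. Functions on $\T^d$ are viewed as periodic functions on $\R^d$, and $|z|_\T$ is the distance from $z$ to $2\pi\Z^d$. We consider the Stratonovich equation
\begin{equation}\label{eq}
d\theta+U(\circ\,dt,x)\cdot\nabla\theta=\kappa\Delta\theta\,dt+G(dt,x),\qquad x\in\T^d .
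\end{equation}
The velocity is given by a finite or infinite sum
\[
U(t,x)=\sum_j\xi_j\big(\cos(k_j\cdot x)\,W^{j,1}_t+\sin(k_j\cdot x)\,W^{j,2}_t\big).
\]
Here $W=(W^{j,1},W^{j,2})_j$ are independent two-sided Brownian motions, $k_j\in\Z^d\setminus\{0\}$, $\xi_j\in\R^d$, $\xi_j\cdot k_j=0$, and $\sum_j|\xi_j|^2|k_j|^m<\infty$ for every $m$. We assume that the lowest modes are present. With $\mathcal K=\{\be_l\}_{l\le d}\cup\{\be_l+\be_m\}_{l<m}$,
\begin{equation}\label{H}
\text{for each }k\in\mathcal K,\text{ the vectors }\xi_j\text{ with }k_j=k\text{ span }k^\perp .
\end{equation}
This covers the usual smooth Kraichnan ensembles, whose Fourier covariance is $q(|k|)(I-k\otimes k/|k|^2)$, as soon as $q(1),q(\sqrt2)>0$.

The source $G$ is a centered Gaussian field independent of $W$. It is Brownian in time, with smooth spatial covariance
\[
\chi(x-y)=\sum_{k\ne0}\chi_k\,\psi_k(x-y),\qquad\psi_k(x)=e^{ik\cdot x},\qquad\chi_k=\chi_{-k}\ge0,\qquad\chi\not\equiv0 .
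\]
The constants $c,C,\gamma>0$ may change from line to line. Unless stated otherwise they depend only on $d$, $(k_j,\xi_j)_j$ and $\chi$. We write $\|\cdot\|_p$ for the norm of $L^p(\Pp)$, and $|\cdot|$ for Euclidean and operator norms.

Let $S_{s,t}$ be the solution operator of \eqref{eq} with $G=0$. It satisfies $\frac d{dt}\|S_{s,t}g\|_{L^2}^2=-2\kappa\|\nabla S_{s,t}g\|_{L^2}^2$. Therefore \eqref{eq} has a unique stationary solution of spatial mean zero, which at time $0$ is
\[
\theta=\int_{-\infty}^0S_{s,0}\,G(ds).
\]
This field is smooth in $x$, and its law is translation invariant. We set $\eps_\kappa=\kappa|\nabla\theta(0)|^2$. The energy identity gives
\begin{equation}\label{mean}
\E\eps_\kappa=\chi(0)/2 .
\end{equation}

\subsection*{Lagrangian formulation}
Let $\beta$ be a Brownian motion in $\R^d$ independent of $W$. We write $\E_\beta$ for the average over $\beta$ with $W$ fixed, and $\cF_t$ for the filtration of $(W,\beta)$ started at time $0$. Let $\Phi^\kappa_{s,t}$ and $\Psi^\kappa_{s,t}$ be the flows on $\R^d$ of
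\[
dX=U(dt,X)+\sqrt{2\kappa}\,d\beta\qquad\text{and}\qquad dZ=U(dt,Z)-U(dt,0)+\sqrt{2\kappa}\,d\beta .
\]
We allow $\kappa=0$ here, omit the index $s$ when $s=0$, and put
\[
\Psi=\Psi^0,\qquad J_{s,t}=\nabla\Psi_{s,t}(0),\qquad P_{s,t}g=\E_\beta[g\circ\Phi^\kappa_{s,t}].
\]
Note that $\Psi$ fixes the origin. Since $\xi_j\cdot k_j=0$, the It\^o and Stratonovich forms of both equations agree.

We use the following facts from \cite{Ku}. The flows consist of smooth volume preserving diffeomorphisms that differ from the identity by periodic maps. They are continuous in $(s,t)$ in every $C^m$ norm, and on bounded time intervals these norms have all moments. The inverse flow is the flow driven by the time reversed noise. Finally, $S_{s,t}g=\E_\beta[g\circ(\Phi^\kappa_{s,t})^{-1}]$.

In particular $(S_{-t,0})_{t\ge0}$ has the law of $(P_t)_{t\ge0}$. Let $\cL$ be a directional derivative at a point, or the difference of the values at two points. Given $W$, the variable $\cL\theta$ is centered Gaussian, and its variance is distributed as
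\[
\cV(\cL)=\int_0^\infty\sum_k\chi_k\,|\cL(P_t\psi_k)|^2\,dt .
\]
Consequently
\begin{equation}\label{gauss}
c\,p\,\|\cV(\cL)\|_p\le\|(\cL\theta)^2\|_p\le C\,p\,\|\cV(\cL)\|_p,\qquad p\ge1 .
\end{equation}

We will use two changes of coordinates. For an adapted process $b_t$, the field $\int U(dt,\cdot+b_t)$ is obtained by rotating each pair $(dW^{j,1},dW^{j,2})$ through the angle $k_j\cdot b_t$. It is thus a copy of $U$, independent of $\beta$. This gives
\begin{equation}\label{comove}
\Phi^\kappa_t(x+\cdot)-\Phi^\kappa_t(x)\overset{\rm law}=\Psi_t,\qquad\Phi^\kappa_t-\Phi^0_t(0)\overset{\rm law}=\Psi^\kappa_t,
\end{equation}
as processes. In the second identity the new velocity depends on $W$ alone, so the identity is compatible with $\E_\beta$.

Next, let $X_t=\Phi^\kappa_{s,t}(x)$ and $\Xi_t=(\Phi^0_{s,t})^{-1}$. By the It\^o--Wentzell formula, $Y_t=\Xi_t(X_t)$ solves
\begin{equation}\label{conj}
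dY=\sqrt{2\kappa}\,\nabla\Xi_t(X_t)\,d\beta+\kappa\,\Delta\Xi_t(X_t)\,dt .
\end{equation}
The same holds with $\Psi$ in place of $\Phi$. For fixed $W$ this is an ordinary It\^o equation in $\beta$, so stochastic calculus may be applied under $\E_\beta$.

\subsection{Moments of the dissipation}
Stretched exponential tails can be read off from polynomial moments normalized by a Gamma function. We use the Mittag-Leffler moments introduced by Taskovi\'c, Alonso, Gamba and Pavlovi\'c \cite{TAGP} for the Boltzmann equation.

\begin{definition}
For $a,\alpha>0$ let $\mathcal E_a(x)=\sum_{n\ge0}x^n/\Gamma(an+1)$ and
\[
\mathcal M_{a}(\alpha,\kappa)=\E\,\mathcal E_a(\alpha\eps_\kappa)=\sum_{n\ge0}\frac{\alpha^n\,\E\eps_\kappa^n}{\Gamma(an+1)} .
\]
\end{definition}

Since $\mathcal E_3(x)\sim\frac13\exp(x^{1/3})$ as $x\to\infty$, the law \eqref{law} corresponds to $a=3$.

\subsection{The main results}
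The first result measures how long the flow lets a test function of mean zero be seen by the source. An \emph{atom} is a real function $\phi$ supported in a ball $\mathsf B\subset\R^d$, with $\int\phi=0$ and $\|\phi\|_{L^2}\le|\mathsf B|^{-1/2}$. For $\phi\in L^1(\R^d)$ put
\[
\cA(\phi)=\int_0^\infty\sum_k\chi_k\Big|\int\phi(x)\,\psi_k(\Phi^\kappa_t(x))\,dx\Big|^2dt .
\]

\begin{lemma}\label{avg}
Assume \eqref{H}. For every $\kappa\in[0,1]$ and every atom $\phi$, whatever the radius of its ball,
\[
\Pp(\cA(\phi)>\lambda)\le Ce^{-c\lambda},\qquad\lambda\ge0 .
\]
\end{lemma}

The second result is the tail law. Define the mutually inverse functions
\[
\omega_\kappa(p)=p^2\min\{p,\kappa^{-1}\},\qquad I_\kappa(x)=\max\{x^{1/3},(\kappa x)^{1/2}\}.
\]

\begin{theorem}[Moments and tails of the dissipation]\label{main}
Assume \eqref{H}. There are $c,C,\kappa_0>0$ such that the following hold.
\begin{itemize}
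\item[(a)] (Upper bound) For $0<\kappa\le1$, $p\ge1$ and $x\ge0$,
\[
\|\eps_\kappa\|_p\le C\,\omega_\kappa(p),\qquad\Pp(\eps_\kappa>x)\le3\,e^{-c\,I_\kappa(x)} .
\]
\item[(b)] (Lower bound) For $0<\kappa\le\kappa_0$, $p\ge1$ and $x\ge1$,
\[
\|\eps_\kappa\|_p\ge c\,\omega_\kappa(p),\qquad\Pp(\eps_\kappa>x)\ge e^{-C\,I_\kappa(x)} .
\]
\end{itemize}
\end{theorem}

\begin{remark}
One has $I_\kappa(x)=x^{1/3}$ exactly when $x\le\kappa^{-3}$. So the law \eqref{law} holds in this range and fails far beyond it. By (a), the laws of $\eps_\kappa$ are tight. Every limit point as $\kappa\to0$ has a tail of order exactly $1/3$.
\end{remark}

\begin{remark}
Since $\Gamma(3n+1)^{1/n}$ is comparable to $n^3$, part (a) gives $\sup_\kappa\mathcal M_3(\alpha,\kappa)<\infty$ for small $\alpha$. Part (b), applied to the term $n=\lfloor1/\kappa\rfloor$, gives $\mathcal M_3(\alpha,\kappa)\to\infty$ as $\kappa\to0$ for large $\alpha$. Thus the Mittag-Leffler moments with $a=3$ have a positive and finite critical rate.
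\end{remark}

\begin{remark}
By (a), \eqref{mean} and H\"older's inequality, $c_q\kappa^{-q/2}\le\E|\nabla\theta(0)|^q\le C_q\kappa^{-q/2}$ for every $q>0$. The gradient therefore has no anomalous scaling and no logarithmic correction. Its intermittency lies entirely in the growth of the constants with $q$.
\end{remark}

\begin{remark}
We do not identify the constant in front of $x^{1/3}$, which depends on the source and on the flow. Nor do we claim that the law of $\eps_\kappa$ converges.
\end{remark}

\subsection{A strategy for proving Theorem \ref{main}}
As explained heuristically in \cite{CFK}, the gradient is the ratio of a scalar fluctuation to a local diffusive length. In our proof the $p$-th moment splits into three factors. The Gaussian source contributes $p$, by \eqref{gauss}. The diffusive length is $\ell\approx\sqrt{\kappa/p}$, which contributes $\kappa\ell^{-2}\approx p$. The time during which the source acts coherently contributes $\min\{p,\kappa^{-1}\}$.

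For the upper bound we differentiate $P_h$ at the time $h=1/p$. This time is short enough for the moments of order $p$ of the Jacobian to be bounded. The result is a function of mean zero at scale $\ell$, which we split into atoms and estimate by Lemma~\ref{avg}.

For the lower bound we follow two particles that start at distance $\ell$. A strong strain first separates them faster than diffusion can blur them. A typical realization of the flow then brings them to a small fixed distance. Finally the flow stays near the identity for a time of order $\min\{p,\kappa^{-1}\}$. The whole scenario has probability at least $e^{-Cp}$.

\section{Averaging lemma}\label{s3}

We first control the distortion of the flow near a trajectory. For integers $m\ge0$ let
\[
K_m=1+|J_{m,m+1}^{-1}|+\sup_{m\le t\le m+1}\ \sup_z\big(|\nabla\Psi_{m,t}(z)|+|\nabla^2\Psi_{m,t}(z)|\big).
\]
The variable $K_m$ is $\cF_{m+1}$-measurable, is independent of $\cF_m$, and has all moments, uniformly in $m$. Given a nonzero deterministic matrix or column vector $M$, put
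\[
\rho_n=|J_nM|,\qquad H_m=\sup_{n\ge m}\frac{|J_{m,n}|\,\rho_m}{\rho_n}\ge1,\qquad\cD(r)=\sum_{m\ge0}H_{m+1}K_m^2\,\rho_m\mathbf 1_{\{\rho_m\le r\}} .
\]
Since $K_m^{-1}\le\rho_{m+1}/\rho_m\le K_m$, we have
\begin{equation}\label{prop}
|J_{m+1,n}|\le H_{m+1}K_m\,\rho_n/\rho_m,\qquad m<n .
\end{equation}
Moreover, if $\rho_0\le r$, then
\begin{equation}\label{over}
\rho_\tau\le\cD(r)\qquad\text{for}\qquad\tau=\min\{n:\rho_n>r\}.
\end{equation}

\begin{lemma}[Distortion estimate]\label{dist}
Uniformly in $M$, $m$ and $r,\lambda>0$,
\[
\E\rho_m^{-1/3}\le Ce^{-\gamma m}\rho_0^{-1/3},\qquad\E[H_m^{1/3}\,|\,\cF_m]\le C,\qquad\Pp(\cD(r)>\lambda r)\le C\lambda^{-1/3}.
\]
In particular $\rho_m\to\infty$ almost surely.
\end{lemma}

\begin{proof}
There is an $\cF_m$-measurable unit vector $u_m$ with $\rho_n\ge\rho_m|J_{m,n}u_m|$ for all $n\ge m$, namely a top left singular vector of $J_mM$. The first two bounds then follow from Lemma~\ref{two}(ii) and Lemma~\ref{furst}.

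Suppose that $\rho$ first visits an interval $(s/2,s]$ at time $m$. A visit at time $m+n$ forces $|J_{m,m+n}u_m|\le2$, which has conditional probability at most $Ce^{-\gamma n}$. So the expected number of visits is at most $C$. Summing over $s=2^{-j}r$, $j\ge0$, we get
\[
\E\,\cD(r)^{1/3}\le\sum_m\E\big[H_{m+1}^{1/3}K_m^{2/3}\rho_m^{1/3}\mathbf 1_{\{\rho_m\le r\}}\big]\le C\sum_m\E\big[\rho_m^{1/3}\mathbf 1_{\{\rho_m\le r\}}\big]\le Cr^{1/3}.
\]
Markov's inequality gives the last bound.
\end{proof}

\begin{proof}[Proof of Lemma \ref{avg}]
A common translation does not change the modulus of a Fourier coefficient. By \eqref{comove} we may therefore assume that $\mathsf B$ is centered at $0$, and replace $\Phi^\kappa$ by $\Psi$. Then $\cA(\phi)=\int_0^\infty F_t\,dt$ with
\[
F_t=\sum_k\chi_k\Big|\int\phi\,\psi_k\circ\Psi_t\Big|^2=\iint\chi\big(\Psi_t(z)-\Psi_t(z')\big)\phi(z)\phi(z')\,dz\,dz'\le\chi(0).
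\]
Let $\ell$ be the radius of $\mathsf B$, take $M=\ell I$, and fix $r\in(0,1]$. Let $\tau=\min\{n:\rho_n>r\}$ and
\[
\mathcal R=\iint|\Psi_\tau(z)-\Psi_\tau(z')|_\T^{-1/2}\,|\phi(z)||\phi(z')|\,dz\,dz' .
\]
We claim that there is a constant $C_0$ such that, on the event $\{\cD(r)\le1/8\}$,
\begin{equation}\label{claim}
\int_0^\tau F_t\,dt\le C_0\qquad\text{and}\qquad\mathcal R\le C_0\,r^{-1/2}.
\end{equation}
By Schur's test and the $L^2$ bound on $\phi$,
\begin{equation}\label{schur}
\mathcal R\le\sup_{z\in\mathsf B}\frac1{|\mathsf B|}\int_{\mathsf B}|\Psi_\tau(z)-\Psi_\tau(z')|_\T^{-1/2}\,dz' .
\end{equation}
If $\tau=0$, then $\ell>r$ and \eqref{claim} follows at once. So let $\tau\ge1$.

We show by induction that
\begin{equation}\label{C1}
\sup_{z\in\mathsf B}|\nabla\Psi_n(z)-J_n|\le\tfrac12|J_n|,\qquad0\le n\le\tau .
\end{equation}
The chain rule gives
\[
\nabla\Psi_n(z)-J_n=\sum_{m<n}J_{m+1,n}\big[\nabla\Psi_{m,m+1}(\Psi_m(z))-J_{m,m+1}\big]\nabla\Psi_m(z).
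\]
If \eqref{C1} holds for all $m<n$, then $|\Psi_m(z)|\le2\rho_m$ and $|\nabla\Psi_m(z)|\le2|J_m|$ on $\mathsf B$. By \eqref{prop}, the sum is at most
\[
\sum_{m<n}H_{m+1}K_m\frac{|J_n|}{|J_m|}\cdot2K_m\rho_m\cdot2|J_m|\le4\cD(r)|J_n|\le\tfrac12|J_n| .
\]
This proves \eqref{C1}.

Now let $n<\tau$ and $t\in[n,n+1]$, so that $|\Psi_t|\le2K_n\rho_n$ on $\mathsf B$. Because $\int\phi=0$, we may subtract $1$ from $\psi_k$. This gives
\[
F_t\le\sum_k\chi_k\min\{1,2|k|K_n\rho_n\}^2\le CK_n\rho_n ,
\]
and therefore $\int_0^\tau F_t\,dt\le C\cD(r)$.

By \eqref{over} and \eqref{C1}, the set $\Psi_\tau(\mathsf B)$ lies in the ball of radius $1/4$. So the distance in \eqref{schur} is the Euclidean one. Choose unit vectors $u,v$ with $u\cdot J_\tau v=|J_\tau|$. Along every chord of $\mathsf B$ parallel to $v$, the function $u\cdot\Psi_\tau$ has derivative at least $|J_\tau|/2$. Integrating along these chords bounds \eqref{schur} by $C(\ell|J_\tau|)^{-1/2}\le Cr^{-1/2}$. The claim is proved.

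Let $E$ be the event that \eqref{claim} holds. It belongs to $\cF_\tau$, and $\Pp(E^c)\le Cr^{1/3}$ by Lemma~\ref{dist}. By the Markov property and Lemma~\ref{two}(i), $\E[F_{\tau+t}\,|\,\cF_\tau]\le Ce^{-\gamma t}\mathcal R$. We split the time integral at $\tau$ and $\tau+\lambda$, and apply Markov's inequality to the last piece:
\[
\Pp\big(\cA(\phi)>C_0+\chi(0)\lambda+1\big)\le Cr^{1/3}+Ce^{-\gamma\lambda}r^{-1/2}.
\]
The choice $r=e^{-\gamma\lambda}$ finishes the proof.
\end{proof}

The usual decomposition of molecules into atoms \cite{CW} removes the condition on the support. For $b\in\R^d$ and $\ell>0$ let
\[
[f]_{b,\ell}^2=\ell^d\int_{\R^d}f(y)^2\big(1+|y-b|/\ell\big)^{d+2}\,dy .
\]
By the Cauchy--Schwarz inequality, $\|f\|_{L^1}\le C[f]_{b,\ell}$.

\begin{corollary}\label{mol}
If $[f]_{b,\ell}<\infty$ and $\int f=0$, then $\|\cA(f)\|_p\le Cp\,[f]_{b,\ell}^2$ for all $p\ge1$.
\end{corollary}

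\begin{proof}
Normalize $[f]_{b,\ell}=1$, and let $\mathsf B_j$ be the ball of center $b$ and radius $2^j\ell$. Then
\[
|\mathsf B_j|^{1/2}\|f\|_{L^2(\mathsf B_j^c)}\le C2^{-j},\qquad\Big|\int_{\mathsf B_j}f\Big|\le\|f\|_{L^1(\mathsf B_j^c)}\le C2^{-j}.
\]
Put $f_j=(f-|\mathsf B_j|^{-1}\int_{\mathsf B_j}f)\mathbf 1_{\mathsf B_j}$ and $f_{-1}=0$. Then $f_j-f_{j-1}$ is $C2^{-j}$ times an atom, and $f_j\to f$ in $L^1$. The functional $\sqrt{\cA}$ is subadditive and, by Fatou's lemma, lower semicontinuous on $L^1$. Lemma~\ref{avg} gives $\|\sqrt{\cA(\phi)}\|_{2p}\le C\sqrt p$ for every atom. Summing over $j$ yields the result.
\end{proof}

\section{Flows that stay near the identity}\label{s4}

The next proposition provides the long coherence time needed for the lower bound.

\begin{proposition}\label{rigid}
For every $\eta>0$ there is $C_\eta$ such that, for all $T\ge0$,
\[
\Pp\Big(\sup_{0\le t\le T}\big(\|\Psi_t-\id\|_{C^2}+\|\Psi_t^{-1}-\id\|_{C^2}\big)\le\eta\Big)\ge e^{-C_\eta(1+T)}.
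\]
\end{proposition}

The proof asks the second half of every dyadic time block to undo the first half approximately. As in the classical lower bound for return probabilities of symmetric random walks, the cost is estimated by the Cauchy--Schwarz inequality. Here it is a covering number. For the link between covering numbers and small ball probabilities of Gaussian measures, see \cite{KL}.

Fix $R=8d$. For periodic $u$ write $|u|_m=\max_{|\alpha|=m}\sup|\partial^\alpha u|$. We use the Landau--Kolmogorov inequalities
\begin{equation}\label{LK}
|u|_m\le C\,|u|_l^{\frac{R-m}{R-l}}\,|u|_R^{\frac{m-l}{R-l}},\qquad l\le m\le R,\quad l\in\{0,1\}.
\end{equation}

\begin{lemma}\label{tame}
There is $\eta_R>0$ with the following property. If $f=\id+u$ and $g=\id+w$ satisfy $|u|_1,|w|_1\le\eta_R$ and $|u|_R,|w|_R\le a$, then $|g\circ f-\id|_R\le3a$.
\end{lemma}

\begin{proof}
We have $g\circ f-\id=u+w\circ f$. For $|\alpha|=R$, the derivative $\partial^\alpha(w\circ f)$ is $(\partial^\alpha w)\circ f$ plus a bounded number of products. Each product has at least two factors. These are derivatives of $u$ or $w$ of orders $m_i\ge1$, with $\sum_i(m_i-1)=R-1$. By \eqref{LK} with $l=1$, each product is at most $C\eta_Ra$.
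\end{proof}

\begin{proof}[Proof of Proposition \ref{rigid}]
Set $\Psi_{t,s}=\Psi_{s,t}^{-1}$ for $s\le t$. Let $\eta_0>0$ be small. By continuity of the flow, there is $t_0\in(0,1]$ such that the event
\[
\Omega_0([0,t_0])=\Big\{\sup_{s,t\in[0,t_0]}\ \max_{m\le R}|\Psi_{s,t}-\id|_m\le\eta_0\Big\}
\]
has probability at least $1/2$. Define $\Omega_0$ in the same way for any interval of length $t_0$. For an interval $I=[s,t]$ of length $2^{j+1}t_0$ with halves $I'$ and $I''$, write $\Psi_I=\Psi_{s,t}$ and define
\[
\Omega_{j+1}(I)=\Omega_j(I')\cap\Omega_j(I'')\cap\big\{|\Psi_I-\id|_0\le4^{-j-1}\eta_0\big\}.
\]
Note that $|\Psi_I^{-1}-\id|_0=|\Psi_I-\id|_0$.

We claim that on $\Omega_j(I)$ both maps $f=\Psi_I^{\pm1}$ satisfy
\begin{equation}\label{blocks}
|f-\id|_0\le4^{-j}\eta_0,\qquad|f-\id|_R\le3^j\eta_0,\qquad\|f-\id\|_{C^2}\le C2^{-j}\eta_0 .
\end{equation}
The first bound holds by definition. The third follows from the first two by \eqref{LK}, since $R\ge16$ and $4^{-7/8}3^{1/8}<1/2$. If $\eta_0$ is small, the second passes from $j$ to $j+1$ by Lemma~\ref{tame}.

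Let $p_j=\Pp(\Omega_j(I))$. Let $\mu_j$ be the law of $\Psi_I$ restricted to $\Omega_j(I)$, a measure of mass $p_j$. Reversing the noise on $I$ preserves its law and replaces $\Psi_I$ by its inverse. By induction, it also preserves the event $\Omega_j(I)$. Hence $\mu_j$ is invariant under $f\mapsto f^{-1}$.

The theorem of Kolmogorov and Tikhomirov \cite{KT} states that the unit ball of $C^R(\T^d)$ is covered by $\exp(C\varrho^{-d/R})$ sets of uniform diameter $\varrho\le1$. So the maps satisfying \eqref{blocks} can be partitioned into Borel cells $\mathcal C_1,\dots,\mathcal C_{N_j}$ of uniform diameter at most $\frac124^{-j-1}\eta_0$, with
\[
\log N_j\le C\,12^{jd/R}=C\,12^{j/8}.
\]
Suppose that $\Omega_j(I')$ and $\Omega_j(I'')$ occur, and that $f=\Psi_{I'}$ and $g^{-1}=\Psi_{I''}^{-1}$ lie in the same cell. Since $g$ is $2$-Lipschitz, $|g\circ f-\id|_0\le2|f-g^{-1}|_0\le4^{-j-1}\eta_0$. Thus $\Omega_{j+1}(I)$ occurs. The two halves are independent, so
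\[
p_{j+1}\ge\sum_{l=1}^{N_j}\mu_j(\mathcal C_l)^2\ge\frac{p_j^2}{N_j}.
\]
Because $12^{1/8}<2$, it follows that
\[
2^{-j}\log(1/p_j)\le\log2+\sum_{l\ge0}2^{-l-1}\log N_l\le C .
\]

Let $j\ge0$ be the least integer with $2^jt_0\ge T$, and suppose that $\Omega_j([0,2^jt_0])$ occurs. For $t\le T$, the map $\Psi_t$ is a composition of at most one dyadic block of each level and one incomplete block of level $0$. The $C^2$ bounds in \eqref{blocks} are summable, so the chain rule gives $\|\Psi_t^{\pm1}-\id\|_{C^2}\le C\eta_0$. It remains to take $\eta_0$ small in terms of $\eta$.
\end{proof}

\section{Proof of the upper bound}\label{s5}

\begin{proof}[Proof of Theorem \ref{main} (a)]
Fix $p\ge1$ and a unit vector $\bn$, and let $\cL g=\bn\cdot\nabla g(0)$. Put
\[
h=1/p,\qquad\ell=\sqrt{\kappa h},\qquad X_t=\Phi^\kappa_t(0),\qquad\mathsf J_{s,t}=\nabla\Phi^\kappa_{s,t}(X_s).
\]
It\^o's formula gives $\|\mathsf J_{s,t}\|_m\le Ce^{Cm(t-s)}$ for $m\ge2$. With $q=2d+4$, define
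\[
\Theta=1+\frac1h\int_0^h\E_\beta\big(|\mathsf J_{0,t}|^q+|\mathsf J_{t,h}|^q\big)\,dt .
\]
Since $ph=1$, the inequalities of Minkowski and Jensen yield
\begin{equation}\label{Theta}
\|\Theta\|_p\le C .
\end{equation}
As $|\cL(P_t\psi_k)|\le|k|\,\E_\beta|\mathsf J_{0,t}|$, the times $t\le h$ contribute at most $C\Theta$ to $\cV(\cL)$.

For later times we use Bismut's formula \cite{Bi} in the variable $\beta$, with $W$ fixed. The Malliavin derivative of $X_h$ at time $t$ is $\sqrt{2\kappa}\,\mathsf J_{t,h}$. Gaussian integration by parts therefore gives, for $g\in C^1_b$,
\[
\cL(P_hg)=\E_\beta[\mathsf M\,g(X_h)],\qquad\mathsf M=\frac1{h\sqrt{2\kappa}}\int_0^h\mathsf J_{0,t}\bn\cdot d\beta_t .
\]
Let $b=\E_\beta X_h$. We apply the Burkholder--Davis--Gundy inequality under $\E_\beta$ to $\mathsf M$, and to the Clark--Ocone representation of $X_h-b$. This gives
\begin{equation}\label{BDG}
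\E_\beta\mathsf M^4\le C\ell^{-4}\Theta,\qquad\E_\beta|X_h-b|^q\le C\ell^q\,\Theta .
\end{equation}
By Lemma~\ref{nash}, given $W$ the point $X_h$ has a density $\pi\le C\ell^{-d}$. Hence
\[
\cL(P_hg)=\int fg,\qquad f(y)=\E_\beta[\mathsf M\,|\,X_h=y]\,\pi(y),\qquad\int f=\E_\beta\mathsf M=0 .
\]
By Jensen's inequality, the Cauchy--Schwarz inequality and \eqref{BDG},
\begin{equation}\label{fnorm}
[f]_{b,\ell}^2\le C\,\E_\beta\Big[\mathsf M^2\big(1+|X_h-b|/\ell\big)^{d+2}\Big]\le C\ell^{-2}\Theta .
\end{equation}

Since $P_t=P_hP_{h,t}$, the times $t\ge h$ contribute to $\cV(\cL)$ the amount
\[
\cV'=\int_h^\infty\sum_k\chi_k\Big|\int f\,P_{h,t}\psi_k\Big|^2dt .
\]
We estimate it in two ways.

First, Jensen's inequality gives $\cV'\le\E_\beta\cA_h(f)$, where $\cA_h$ is the functional $\cA$ built from the flow $(\Phi^\kappa_{h,h+t})_{t\ge0}$. This flow is independent of $\cF_h$, while $f$ and $b$ are $\cF_h$-measurable. We apply Corollary~\ref{mol} conditionally on $\cF_h$, and then use \eqref{fnorm} and \eqref{Theta}. The result is $\|\cV'\|_p\le Cp\,\ell^{-2}$.

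Second, Lemma~\ref{nash} gives $\sup|P_{h,h+t}\psi_k|\le\min\{1,C(\kappa t)^{-d/2}\}$ for $k\neq0$. Therefore $\cV'\le C\kappa^{-1}\|f\|_{L^1}^2$, and $\|\cV'\|_p\le C\kappa^{-1}\ell^{-2}$.

Altogether,
\[
\kappa\|\cV(\cL)\|_p\le C\kappa+C\kappa\ell^{-2}\min\{p,\kappa^{-1}\}\le Cp\min\{p,\kappa^{-1}\}.
\]
We insert this in \eqref{gauss} and sum over $\bn=\be_1,\dots,\be_d$, to obtain $\|\eps_\kappa\|_p\le C\omega_\kappa(p)$, where we may take $C\ge1$.

Markov's inequality now gives $\Pp(\eps_\kappa>eC\omega_\kappa(p))\le e^{-p}$ for $p\ge1$. Take $p=I_\kappa(x/(eC))$, which is at least $(eC)^{-1/2}I_\kappa(x)$. This proves the tail bound if $p\ge1$. If $p<1$, then $3e^{-p}>1$ and there is nothing to prove.
\end{proof}

\section{Proof of the lower bound}\label{s6}

\begin{proof}[Proof of Theorem \ref{main} (b)]
Fix $k_0$ with $\chi_{k_0}>0$. Let $\delta\in(0,1)$ be a small constant, to be chosen, and set $L=\delta^{-10}$ and $\kappa_0=L^{-4}$. In Steps 1--3 the constants do not depend on $\delta$, except where indicated. For $p\le L^4$ the moment bound follows from \eqref{mean}, so we assume $p\ge L^4$ and $\kappa\le\kappa_0$. Put
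\[
h=p^{-1/2},\qquad g(t)=1+pt,\qquad\ell=\frac{L\sqrt\kappa}{g(h)},\qquad\bn=\frac{\be_1+\be_2}{\sqrt2}.
\]
Let $\cL u=u(\ell\bn)-u(0)$, and let $Z^\nu_t=\Psi^\kappa_t(\nu\ell\bn)$ for $\nu\in\{0,1\}$. By \eqref{comove}, the variable $\cV(\cL)$ stochastically dominates
\begin{equation}\label{V0}
\cV_0=\chi_{k_0}\int_0^\infty\big|\E_\beta\psi_{k_0}(Z_t^1)-\E_\beta\psi_{k_0}(Z^0_t)\big|^2dt .
\end{equation}

\smallskip
\noindent\emph{Step 1: a strong strain.}
Let $v(z)=(\sin z_2,\sin z_1,0,\dots,0)$ and $B=\nabla v(0)$. The matrix $B$ is symmetric, and
\[
|B|=1,\qquad B\bn=\bn,\qquad z\cdot v(z)\le|z|^2,\qquad|v(z)-Bz|\le|z|^2 .
\]
By \eqref{H}, $v$ is a finite linear combination of the fields $\xi_j\sin(k_j\cdot z)$. So there is a Cameron--Martin shift of $W$ on $[0,h]$ that adds the drift $(g'/g)\,v$ to the equation for $Z$. Let $\widetilde\Pp$ be the shifted law. Since $\int_0^h(g'/g)^2dt\le p$, we have $\E(d\widetilde\Pp/d\Pp)^2\le e^{Cp}$. By the Cauchy--Schwarz inequality,
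\begin{equation}\label{CM}
\Pp(E)\ge e^{-Cp}\,\widetilde\Pp(E)^2\qquad\text{for every event }E .
\end{equation}

Write $Z=Z^\nu$ and $m(t)=g(t)^{-4}\,\widetilde\E|Z_t|^4$. On $[0,h]$, It\^o's formula gives $m'\le Cm+C\kappa g^{-2}\sqrt m$. Since $\int_0^hg^{-2}\le1/p$ and $\kappa/p\le4\ell^2$, it follows that $m\le C\ell^4$.

Let $\widetilde U$ be the velocity with its shift removed, which has the law of $U$ under $\widetilde\Pp$. Put $y=g(h)\ell\bn=L\sqrt\kappa\,\bn$. Duhamel's formula reads
\[
Z_h-\nu y=\int_0^he^{B\log\frac{g(h)}{g(t)}}\Big[\frac{g'}g\big(v(Z)-BZ\big)dt+\widetilde U(dt,Z)-\widetilde U(dt,0)+\sqrt{2\kappa}\,d\beta\Big].
\]
The matrix in front has norm $g(h)/g(t)$. Therefore
\begin{equation}\label{step1}
\begin{aligned}
\big(\widetilde\E|Z^\nu_h-\nu y|^2\big)^{1/2}&\le Cg(h)\big(g(h)\ell^2+\ell\sqrt h+\sqrt{\kappa/p}\,\big)\\
&\le C\sqrt\kappa\,\big(L^2\sqrt\kappa+Lp^{-1/4}+1\big)\le C\sqrt\kappa .
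\end{aligned}
\end{equation}
The two particles are thus separated by $L\sqrt\kappa$, with errors of order $\sqrt\kappa$.

\smallskip
\noindent\emph{Step 2: typical stretching.}
We move the origin of time to $h$. After this time the noise has the same law under $\widetilde\Pp$ as under $\Pp$, and it is independent of the past. We use the notation of Section~\ref{s3} with $M=y$. Note that $\rho_0=L\sqrt\kappa\le\delta$. Let
\[
\tau=\min\{n:\rho_n>\delta\},\qquad t_*=\tau+1,\qquad y_*=J_{t_*}y .
\]
There is a constant $C_1\ge1$ such that the event $E_1$ on which
\[
\cD(\delta)\le C_1\delta,\quad\cD(C_1\delta)\le C_1^2\delta,\quad K_\tau\le C_1,\quad|k_0\cdot y_*|\ge\rho_\tau/C_1
\]
has probability at least $3/4$. For the first two conditions this follows from Lemma~\ref{dist}. For the last two we use the Markov property at $\tau$, together with the following consequence of Lemma~\ref{two}(ii): for unit vectors $u$ and all $a,\lambda>0$,
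\[
\Pp(|k_0\cdot J_1u|\le a)\le\Pp(|J_1|>\lambda)+C(a\lambda^{d-1})^{1/2}.
\]
On $E_1$, by \eqref{over}, we have $\rho_m\le C_1\delta$ for $m\le\tau$, and
\begin{equation}\label{ystar}
|y_*|\le C_1^2\delta,\qquad|k_0\cdot y_*|\ge\delta/C_1 .
\end{equation}

Write $Z^\nu_{m+1}=\Psi_{m,m+1}(Z^\nu_m)+\zeta^\nu_m$. Gronwall's lemma gives $\widetilde\E[|\zeta^\nu_m|^2\,|\,\cF_m]\le C\kappa$. Define
\[
\cN=\sum_{\nu=0,1}\Big(H_0\frac{|Z^\nu_0-\nu y|}{\rho_0}+\sum_{m\ge0}H_{m+1}K_m\frac{|\zeta^\nu_m|}{\rho_m}\Big).
\]
By \eqref{step1} and Lemma~\ref{dist},
\[
\widetilde\E\,\cN^{1/3}\le C(\sqrt\kappa/\rho_0)^{1/3}=CL^{-1/3}.
\]
Hence $\widetilde\Pp(\cN>\delta)\le C\delta^3$. For small $\delta$, the event $E_2=\{\E_\beta\mathbf 1_{\{\cN>\delta\}}\le\delta^2\}$ therefore has $\widetilde\Pp$-probability at least $3/4$.

Suppose that $E_1$ occurs, that $\cN\le\delta$, and that $(1+4C_1^2)\delta\le1$. We claim that
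\begin{equation}\label{track}
|Z^\nu_n-\nu J_ny|\le\rho_n\big(\cN+4\cD(C_1\delta)\big)\le\rho_n,\qquad0\le n\le t_* .
\end{equation}
If this holds for all $m<n$, then $|Z^\nu_m|\le2\rho_m$. Since $|\Psi_{m,m+1}(z)-J_{m,m+1}z|\le K_m|z|^2$, we get
\[
|Z^\nu_n-\nu J_ny|\le|J_n|\,|Z^\nu_0-\nu y|+\sum_{m<n}|J_{m+1,n}|\big(4K_m\rho_m^2+|\zeta^\nu_m|\big).
\]
Now $|J_n|\le H_0\rho_n/\rho_0$ and \eqref{prop} give \eqref{track} for $n$.

It follows that on $E_1\cap E_2$, for some constant $C_2$,
\begin{equation}\label{clouds}
\E_\beta\min\{1,|Z^\nu_{t_*}-\nu y_*|\}\le C_2\delta^2,\qquad\nu=0,1 .
\end{equation}
Let $E$ be the event that \eqref{ystar} and \eqref{clouds} hold. It depends only on $W$ up to the stopping time $t_*$, and it contains $E_1\cap E_2$. So $\widetilde\Pp(E)\ge1/2$, and \eqref{CM} gives $\Pp(E)\ge\frac14e^{-Cp}$.

\smallskip
\noindent\emph{Step 3: a long pause.}
Let $T=\min\{p,\delta^4/\kappa\}$. Let $E'$ be the event of Proposition~\ref{rigid}, with $\eta=\delta^2$, for the flow $(\Psi_{t_*,t_*+t})_{0\le t\le T}$. By the Markov property at $t_*$, it is independent of $E$. Since $T\le p$,
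\[
\Pp(E\cap E')\ge e^{-C_\delta\,p},
\]
with $C_\delta$ depending on $\delta$. On $E'$, equation \eqref{conj} for $\Psi_{t_*,t}^{-1}(Z^\nu_t)$ shows that
\[
\E_\beta|Z^\nu_t-Z^\nu_{t_*}|\le C\big(\delta^2+\sqrt{\kappa T}+\kappa T\big)\le C\delta^2,\qquad t_*\le t\le t_*+T .
\]
On $E\cap E'$ and for these times, \eqref{ystar} and \eqref{clouds} then give
\[
\big|\E_\beta\psi_{k_0}(Z_t^1)-\E_\beta\psi_{k_0}(Z^0_t)\big|\ge|e^{ik_0\cdot y_*}-1|-C\delta^2\ge\frac{\delta}{2C_1}-C\delta^2\ge\frac\delta{4C_1},
\]
provided that $\delta$ is small. We now fix $\delta$, and let the constants depend on it.

\smallskip
\noindent\emph{Step 4: conclusion.}
By \eqref{V0}, we have $\cV_0\ge cT$ with probability at least $e^{-Cp}$. Therefore $\|\cV(\cL)\|_p\ge c\min\{p,\kappa^{-1}\}$. On the other hand, $\cL\theta=\ell\int_0^1\bn\cdot\nabla\theta(s\ell\bn)\,ds$. Minkowski's inequality, translation invariance and \eqref{gauss} give
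\[
\|\eps_\kappa\|_p\ge\kappa\ell^{-2}\|(\cL\theta)^2\|_p\ge\frac p{L^2}\cdot cp\,\|\cV(\cL)\|_p\ge c\,\omega_\kappa(p).
\]

For the tail we apply the Paley--Zygmund inequality to $\eps_\kappa^p$. By part (a) and $\omega_\kappa(2p)\le8\omega_\kappa(p)$,
\[
\Pp\big(\eps_\kappa>\tfrac12\|\eps_\kappa\|_p\big)\ge(1-2^{-p})^2\bigg(\frac{\|\eps_\kappa\|_p}{\|\eps_\kappa\|_{2p}}\bigg)^{2p}\ge e^{-Cp},\qquad p\ge1 .
\]
Given $x\ge1$, take $p=I_\kappa(C'x)$, with $C'\ge1$ so large that $\frac12\|\eps_\kappa\|_p\ge x$. Then $1\le p\le\sqrt{C'}\,I_\kappa(x)$, and the proof is complete.
\end{proof}

\appendix
\section{}

We collect the estimates on the two-point motion, on the Jacobian and on the Green function that were used above. Let
\[
A(z)=\sum_j\big(1-\cos(k_j\cdot z)\big)\,\xi_j\otimes\xi_j,\qquad A_0(z)=\frac12\sum_j(k_j\cdot z)^2\,\xi_j\otimes\xi_j .
\]
Both matrices are divergence free. The diffusions $\Psi_t(z)-\Psi_t(z')$ and $J_tz$ have the generators $\nabla\cdot(A\nabla)$ and $\nabla\cdot(A_0\nabla)$, respectively.

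\begin{lemma}[Ellipticity]\label{ell}
We have $c|z|_\T^2I\le A(z)\le C|z|_\T^2I$ and $c|z|^2I\le A_0(z)\le C|z|^2I$.
\end{lemma}

\begin{proof}
The upper bounds are clear. Let $w$ be a unit vector. No two elements of $\mathcal K$ are parallel, so \eqref{H} gives $\sum_{j:\,k_j=k}(\xi_j\cdot w)^2\ge c$ for all $k\in\mathcal K$ with at most one exception. Each $\be_l$ is one of the remaining vectors or a difference of two of them. Hence
\[
w\cdot A(z)w\ge c\sum_l\operatorname{dist}(z_l,2\pi\Z)^2=c|z|_\T^2 .
\]
The bound for $A_0$ follows by rescaling $z\to0$.
\end{proof}

The two-point motion is the standard tool for mixing by stochastic flows \cite{BS,GY}. The proof below uses weighted energy estimates for its degenerate parabolic equation, an approach taken in \cite{Ro} for rough Kraichnan flows.

\begin{lemma}[Two-point estimates]\label{two}
\begin{itemize}
\item[(i)] For $t\ge0$, $\ |\E\chi(\Psi_t(z)-\Psi_t(z'))|\le Ce^{-\gamma t}|z-z'|_\T^{-1/2}$.
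\item[(ii)] For $|u|=1$, $t\ge1$ and Borel sets $\mathcal O\subset\R^d$, $\ \Pp(J_tu\in\mathcal O)\le Ce^{-\gamma t}|\mathcal O|^{1/2}$. Consequently $\E|J_nu|^{-1/3}\le Ce^{-\gamma n}$ for $n\ge0$, with a smaller $\gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
Integration by parts gives Hardy's inequality $\int w^2\le4d^{-2}\int|z|^2|\nabla w|^2$ on $\R^d$. Now let $w$ be a function on $\T^d$, and let $\bar w$ be its mean over the connected set $\{|z|_\T>1\}$. We use Poincar\'e's inequality on this set, and Hardy's inequality for $w-\bar w$ cut off smoothly to $\{|z|<2\}$. This gives
\[
\int_{\T^d}(w-\bar w)^2\le C\int_{\T^d}|z|_\T^2\,|\nabla w|^2 .
\]

The function $w(t,z)=\E\chi(\Psi_t(z))$ is smooth, has mean zero, and solves $\partial_tw=\nabla\cdot(A\nabla w)$. By Lemma~\ref{ell} and the last inequality, $\|w(t)\|_{L^2}\le Ce^{-\gamma t}$. Let $\varrho=|z|_\T>0$. After rescaling space by $\varrho$, the equation is uniformly parabolic on the ball of center $z$ and radius $\varrho/2$, with constants independent of $z$. Moser's local bound \cite{Mo} states that a solution of such an equation is controlled pointwise by its $L^2$ norm on the backward unit cylinder. Thus, for $t\ge1$,
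\[
|w(t,z)|\le C\varrho^{-d/2}\sup_{t-1\le s\le t}\|w(s)\|_{L^2}\le C\varrho^{-d/2}e^{-\gamma t}.
\]
Interpolating with $|w|\le\chi(0)$ gives (i).

For $f\in C_c^\infty(\R^d)$, the function $\E f(J_tz)$ is of Schwartz class in $z$. The same argument, with $A_0$ and Hardy's inequality, gives $|\E f(J_tu)|\le Ce^{-\gamma t}\|f\|_{L^2}$. The first claim of (ii) follows by approximation. In particular $\Pp(|J_nu|\le a)\le\min\{1,Ce^{-\gamma n}a^{d/2}\}$, and integration in $a$ gives the second claim.
\end{proof}

The next proof uses Furstenberg's martingale, see \cite{BL}.

\begin{lemma}[Maximal estimate]\label{furst}
For $|u|=1$ and $\lambda>0$, $\ \Pp(\sup_n|J_n|/|J_nu|>\lambda)\le C\lambda^{-1/2}$.
\end{lemma}

\begin{proof}
We have $dJ=\sum_jB_jJ\,dW^{j,2}$ with $B_j=\xi_jk_j^{T}$ and $B_j^2=0$. By time reversal, $J_1^T$ has the law of the solution at time $1$ of the same equation with $B_j^T$ in place of $B_j$. Since
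\[
\sum_j(\zeta\cdot B_j^Tw)^2=2\,w\cdot A_0(\zeta)w\ge c|\zeta|^2|w|^2,
\]
the latter equation induces an elliptic diffusion on $S^{d-1}$. This diffusion has an invariant probability measure $\mu$ with a bounded density. Hence $\int|u'\cdot w|^{-1/2}\mu(dw)\le C$ and $\int|u'\cdot w|^{1/2}\mu(dw)\ge c$ for all unit vectors $u'$.

Since $J_{n+1}^T=J_n^TJ_{n,n+1}^T$ and $\mu$ is invariant, the sequence
\[
N_n=\int\bigg(\frac{|J_n^Tw|}{|u\cdot J_n^Tw|}\bigg)^{1/2}\mu(dw)
\]
is a nonnegative martingale with $N_0\le C$. We have $|u\cdot J_n^Tw|\le|J_nu|$. Also $|J_n^Tw|\ge|J_n|\,|u'\cdot w|$, where $u'$ is a top left singular vector of $J_n$. Thus $N_n\ge c(|J_n|/|J_nu|)^{1/2}$, and Doob's inequality concludes the proof.
\end{proof}

\begin{lemma}[Nash estimate]\label{nash}
For $s<t$, almost surely,
\[
\|P_{s,t}g\|_{L^\infty}\le C(\kappa(t-s))^{-d/2}\|g\|_{L^1}.
\]
This holds for $g\in L^1(\R^d)$, and for $g\in L^1(\T^d)$ of mean zero. The constant is deterministic.
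\end{lemma}

\begin{proof}
Fix $W$. By \eqref{conj}, the process $Y$ has the generator $w\mapsto\kappa[\Delta(w\circ\Xi_t)]\circ\Xi_t^{-1}$. Since $\Xi_t$ preserves volume, this operator is symmetric, with Dirichlet form $\kappa\int|\nabla(w\circ\Xi_t)|^2$. For the same reason, Nash's inequality takes the form
\[
\|w\|_{L^2}^{2+4/d}\le C\,\|\nabla(w\circ\Xi_t)\|_{L^2}^2\,\|w\|_{L^1}^{4/d},
\]
with $C$ depending only on $d$. It holds on $\R^d$, and on $\T^d$ for $w$ of mean zero. The evolution and its adjoint contract $L^1$ and preserve the mean. As in \cite{Na}, the energy identity bounds both of them from $L^1$ to $L^2$ by $C(\kappa\sigma)^{-d/4}$ over any time interval of length $\sigma$. Duality and composition give the stated bound for $Y$. Since $X_t=\Xi_t^{-1}(Y_t)$, it also holds for $X$.
\end{proof}

\end{document}
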